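\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bo}{{\rm O}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[P\'olya's conjecture for solids of revolution and ellipsoids]{P\'olya's conjecture for solids of revolution and ellipsoids, and a P\'olya inequality for the Robin Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's conjecture for the Dirichlet eigenvalues of every open set of finite volume in $\R^d$ whose sections by some family of parallel hyperplanes are balls. This covers all convex bodies of revolution, in every dimension, and all ellipsoids in $\R^3$. For the Robin Laplacian we obtain the same inequality with an explicit boundary term added to the volume. On disjoint unions of convex planar domains with area $A$ and perimeter $L$ it reads $\lambda_k\geq 4\pi k/(A+L/\alpha)$, and both terms in the denominator are optimal.
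\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be an open set of finite volume $|\Omega|$. We are concerned with the equation $\Delta u+\lambda u=0$ in $\Omega$, subject to either
\[
 u=0 \ \text{ on }\partial\Omega\quad\text{(Dirichlet)}
 \qquad\text{or}\qquad
 \frac{\partial u}{\partial n}+\alpha u=0\ \text{ on }\partial\Omega\quad\text{(Robin)}.
\]
In the second case $\Omega$ is bounded and Lipschitz, $n$ is its outer unit normal and $\alpha>0$. We write $\gamma_k(\Omega)$ and $\lambda_k(\Omega,\alpha)$, $k\geq1$, for the respective eigenvalues, in increasing order and with multiplicities. P\'olya's conjecture~\cite{poly1} asserts that the leading term in the Weyl asymptotics is a lower bound for every Dirichlet eigenvalue, that is,
\begin{equation}\label{eq:polya}
 \gamma_k(\Omega)\geq 4\pi^2\left(\frac{k}{\omega_d|\Omega|}\right)^{2/d},\qquad k=1,2,\dots,
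\end{equation}
where $\omega_d$ is the volume of the unit ball.

P\'olya proved \eqref{eq:polya} for tiling domains~\cite{poly2}. For arbitrary sets, the work of Berezin~\cite{bere} and of Li and Yau~\cite{liyau} gives it up to a factor $d/(d+2)$, which has recently been improved in~\cite{spec,waxi}. The case of the ball was settled only in 2023, by Filonov, Levitin, Polterovich and Sher~\cite{flps1}, and annuli~\cite{flps2} and spherical shells~\cite{li} followed. These proofs rest on separation of variables and estimates for Bessel functions. In the plane the picture has since changed considerably, as Tang and Wang~\cite{tawa} have proved \eqref{eq:polya} for all bounded simply connected domains.

Much less is known in three or more dimensions. Apart from tiling domains, balls and shells, the examples we are aware of are certain Cartesian products~\cite{hewa,lapt} and certain domains obtained by cutting a symmetric one into congruent pieces~\cite{frsa}. They do not include, for instance, a general spheroid or circular cone.

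Our first aim is to prove the conjecture for a class of domains which depends on arbitrary functions, and on which the variables do not separate in general. We say that an open set $\Omega\subset\R^d$ has \emph{round sections} if, in suitable orthonormal coordinates $x=(t,y)\in\R\times\R^{d-1}$, each section
\[
 \Omega_t=\{y\in\R^{d-1}:(t,y)\in\Omega\}
\]
is either empty or a ball. Nothing further is assumed about the way in which the centre and the radius $R(t)$ of this ball depend on $t$.

\begin{thmx}[P\'olya's conjecture for domains with round sections]\label{thm:dirichlet}
Let $d\geq2$. Every nonempty open set $\Omega\subset\R^d$ of finite volume with round sections satisfies \eqref{eq:polya} for all $k\geq1$.
\end{thmx}

For bounded planar sets this is contained in~\cite{tawa}, so its interest lies in the case $d\geq3$.

\begin{corx}[Solids of revolution and ellipsoids]\label{cor:examples}
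Inequality \eqref{eq:polya} holds for all $k\geq1$ on
\begin{enumerate}
\item every open solid of revolution $\{(t,y):|y|<R(t)\}$ of finite volume, and in particular every convex body of revolution, in any dimension;
\item every right or oblique cone whose base is a $(d-1)$-dimensional ball;
\item every ellipsoid in $\R^3$.
\end{enumerate}
\end{corx}

\begin{proof}
Only the last case needs an argument, and it is a classical one. Let the ellipsoid be $\{\sum a_ix_i^2<1\}$ with $0<a_1\leq a_2\leq a_3$ and $a_1<a_3$. Then
\[
 \sum a_ix_i^2=a_2|x|^2+\ell_+(x)\ell_-(x),\qquad \ell_\pm(x)=\sqrt{a_3-a_2}\,x_3\pm\sqrt{a_2-a_1}\,x_1 .
\]
On a plane where $\ell_+$ is constant the product $\ell_+\ell_-$ is affine, so the section is a disk or is empty.
\end{proof}

Further examples arise in the usual ways. By Dirichlet bracketing, \eqref{eq:polya} passes to any domain finitely many copies of which tile one of the above. By Laptev's theorem~\cite{lapt}, it also passes to their products with arbitrary open sets of finite volume.

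Our second aim concerns the question, raised by Freitas and Kennedy~\cite{frke}, of what should replace \eqref{eq:polya} for the Robin problem. No bound of Weyl order can depend on $\alpha$ and the volume alone, since on $k$ equal balls of fixed total volume the $k^{\rm th}$ eigenvalue grows only like $k^{1/d}$~\cite{anfrke}. In~\cite{frke} the power of $k$ is lowered accordingly, and the optimal exponents are shown to be $2/3$ for rectangles and $1/2$ for their disjoint unions. We show that one may instead keep both the Weyl exponent and the Weyl constant, provided a boundary term is added to the volume.

For a bounded Lipschitz set with round sections we write $n=(n_t,n_y)$, and at a boundary point $(t,y)$ we put $K=|n_y|/R(t)$, with $K=0$ if $\Omega_t$ is empty. On a smooth solid of revolution, $K$ is the principal curvature along the parallels.

\begin{thmx}[P\'olya inequality for the Robin Laplacian]\label{thm:robin}
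Let $\Omega\subset\R^d$, $d\geq2$, be a bounded Lipschitz open set with round sections, and suppose that $\alpha>\frac{d-2}{2}K$ almost everywhere on $\partial\Omega$. Then, for all $k\geq1$,
\[
 \lambda_k(\Omega,\alpha)\geq4\pi^2\left(\frac{k}{\omega_dV_\alpha(\Omega)}\right)^{2/d},
 \qquad\text{where}\quad
 V_\alpha(\Omega)=|\Omega|+\int_{\partial\Omega}\frac{d\sigma}{\alpha-\frac{d-2}{2}K}.
\]
\end{thmx}

\begin{remark}
For $d\geq3$ the curvature term cannot simply be dropped. Indeed, $\lambda_1(\Omega,\alpha)\leq\alpha|\partial\Omega|/|\Omega|$, so that $\lambda_1^{d/2}(|\Omega|+|\partial\Omega|/\alpha)\to0$ as $\alpha\to0$.
\end{remark}

In the plane the curvature disappears and there is no restriction on $\alpha$. The next statement applies in particular to both families studied in~\cite{frke}.

\begin{corx}[The planar case]\label{cor:planar}
Let $\Omega\subset\R^2$ be a finite union of bounded convex domains with disjoint closures, of total area $A$ and total perimeter $L$. Then, for all $\alpha>0$ and $k\geq1$,
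\begin{equation}\label{eq:planar}
 \lambda_k(\Omega,\alpha)\geq\frac{4\pi k}{A+L/\alpha}.
\end{equation}
Neither $A$ nor $L$ can be multiplied by a constant smaller than one, and for $L$ this is so for each fixed $k$.
\end{corx}

\begin{proof}
By Theorem~\ref{thm:robin}, a component with area $A_i$ and perimeter $L_i$ has at most $\lambda(A_i+L_i/\alpha)/(4\pi)$ eigenvalues in $(0,\lambda]$. Adding these bounds gives \eqref{eq:planar}. The claim about $A$ follows on letting $\alpha\to\infty$ and then using the Weyl asymptotics. On $k$ disks of radius $r$ we have $\lambda_k/\alpha\to2/r=4\pi k/L$ as $\alpha\to0$, which proves the claim about $L$.
\end{proof}

Thus \eqref{eq:planar} becomes P\'olya's inequality as $\alpha\to\infty$ and, for $k=1$, the isoperimetric inequality as $\alpha\to0$. On $k$ equal squares, which are extremal among unions of rectangles for large $k$~\cite{frke}, its two sides behave like $4\alpha(k/A)^{1/2}$ and $\pi\alpha(k/A)^{1/2}$, respectively.

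The proofs have two ingredients, both involving the operator $B=(1+\Delta_y)_+^{1/2}$ acting in the variable $y$. The first is a bound for the phase of a matrix determinant as $t$ increases, which produces exactly the Weyl constant and uses no geometry. It is a variant of the matrix Pr\"ufer method~\cite[Chapter~10]{atki}, and is close in spirit to the theory of dissipative Volterra operators~\cite{gokr}. The second ingredient, which is the main point, is the inequality
\begin{equation}\label{eq:intro-ball}
 \int_D\left(u^2-|\nabla u|^2\right)dy\leq\int_D(Bu)^2\,dy,\qquad u\in H^1_0(D),
\end{equation}
for every ball $D\subset\R^{d-1}$. It would be trivial if the last integral were taken over the whole space. That it suffices to integrate over $D$ is what makes the volume of $\Omega$ appear. In the proof of Theorem~\ref{thm:dirichlet} the shape of the sections is used only through \eqref{eq:intro-ball}. We make no claim here about other sections or about the Neumann problem.

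Section~\ref{sec:notation} fixes the notation. The phase estimate is proved in Section~\ref{sec:phase}, and \eqref{eq:intro-ball} is proved in Section~\ref{sec:ball} in a form which allows for boundary values. Theorems~\ref{thm:dirichlet} and~\ref{thm:robin} are deduced in Section~\ref{sec:proofs}. The Appendix contains a uniqueness result for a convolution equation on an interval, on which Section~\ref{sec:ball} relies.

\section{Notation and basic properties}\label{sec:notation}

Throughout, $m=d-1$ and $\hat f(\xi)=\int f(y)e^{-i\xi\cdot y}\,dy$. Quadratic forms act on real-valued functions, and complex powers are principal ones.

We recall that $\lambda_k(s\Omega,\alpha/s)=s^{-2}\lambda_k(\Omega,\alpha)$ and $\gamma_k(s\Omega)=s^{-2}\gamma_k(\Omega)$ for $s>0$, while $V_{\alpha/s}(s\Omega)=s^dV_\alpha(\Omega)$. By the variational characterisation of the eigenvalues and density, if $\lambda_k(\Omega,\alpha)<1$ then
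\begin{equation}\label{eq:negative}
 \int_\Omega|\nabla u|^2\,dx+\alpha\int_{\partial\Omega}u^2\,d\sigma<\int_\Omega u^2\,dx
\end{equation}
for all nonzero $u$ in some $k$-dimensional subspace of $C^\infty(\overline\Omega)$. If $\gamma_k(\Omega)<1$, the same holds without the boundary term on a $k$-dimensional subspace of $C_c^\infty(\Omega)$.

Let $B$ be the Fourier multiplier on $\R^m$ with symbol $(1-|\xi|^2)_+^{1/2}$. It is the convolution with a real, radial, smooth and bounded function $b$, so it maps compactly supported measures to smooth functions. The integral of the symbol is half the volume of the unit ball of $\R^d$, and hence
\begin{equation}\label{eq:b0}
 b(0)=\frac{\pi\omega_d}{(2\pi)^d}.
\end{equation}
For $y\in\R^m$ we define the real function $e_y\in L^2(\R^m)$ by $\hat e_y(\xi)=(1-|\xi|^2)_+^{1/4}e^{-i\xi\cdot y}$. For bounded $f$ with compact support,
\begin{equation}\label{eq:ey}
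 \|e_y\|^2=b(0),\qquad B^{1/2}f=\int f(y)e_y\,dy,\qquad Bf(y)=\langle B^{1/2}f,e_y\rangle .
\end{equation}
On functions of $(t,y)$, the operator $B$ acts in $y$ for each fixed $t$.

For $\zeta\in\C^N$ we have $2(\re\sqrt{\zeta\cdot\zeta})^2=|\zeta\cdot\zeta|+\re(\zeta\cdot\zeta)\leq2|\re\zeta|^2$. Taking $\zeta=(i,\kappa)$ and $\zeta=(1,i\xi)$, with $\kappa\in\C$ and $\xi\in\C^m$, gives
\begin{equation}\label{eq:roots}
 |\im\sqrt{1-\kappa^2}|\leq|\re\kappa|,\qquad|\re\sqrt{1-\xi\cdot\xi}|\leq1+|\im\xi|.
\end{equation}
We shall combine this with the Paley--Wiener--Schwartz theorem~\cite[Theorem~7.3.1]{horm}: an entire function bounded by $C(1+|\xi|)^Ne^{R|\im\xi|}$ is the Fourier transform of a distribution supported in the closed ball of radius $R$ about the origin.

\section{A counting estimate via a matrix phase function}\label{sec:phase}

\begin{proposition}\label{prop:phase}
Let $\mu_0\leq\mu$ be finite positive Borel measures on $\R\times\R^m$, and assume that the projection of $\mu_0$ onto the $t$-axis is absolutely continuous. Let $E$ be a $k$-dimensional space of real, bounded, compactly supported Borel functions. Suppose that each nonzero $U\in E$ has distributional derivative $\partial_tU=g_U\,\mu$, where $g_U\in L^2(\mu)$ and
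\begin{equation}\label{eq:hypothesis}
 \int g_U^2\,d\mu<\int(BU)^2\,d\mu_0 .
\end{equation}
Then $k\leq(2\pi)^{-d}\omega_d\,\mu(\R^d)$.
\end{proposition}

\begin{proof}
1. We first smooth the problem in $t$. For $U\in E$ put
\[
 z_U(t)=\int_{\{s<t\}}g_U(s,y)\,e_y\,d\mu(s,y)\in L^2(\R^m).
\]
This function is bounded, and continuous outside a countable set. It has the same distributional derivative as $B^{1/2}U(t,\cdot)$, and both vanish for large negative $t$, so the two agree almost everywhere. In particular $z_U$ has compact support, and $BU(s,y)=\langle z_U(s),e_y\rangle$ holds $\mu_0$-almost everywhere.

Let $\varrho_\delta\geq0$ be a standard mollifier on $\R$, and set $z_U^\delta=\varrho_\delta*z_U$ and $d\mu_t(s,y)=\varrho_\delta(t-s)\,d\mu(s,y)$. Then
\begin{equation}\label{eq:zprime}
 (z_U^\delta)'(t)=\int g_U\,e_y\,d\mu_t,\qquad\int_\R\mu_t\,dt=\mu .
\end{equation}
By dominated convergence,
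\[
 \int\!\!\int_\R\langle z_U^\delta(t),e_y\rangle^2\varrho_\delta(t-s)\,dt\,d\mu_0(s,y)\longrightarrow\int(BU)^2\,d\mu_0
 \qquad\text{as }\delta\to0 .
\]
These are quadratic forms on a finite-dimensional space, and $\mu_0\leq\mu$. By \eqref{eq:hypothesis} we may therefore fix $\delta>0$ such that
\begin{equation}\label{eq:smoothed}
 \int_\R\int\left(g_U^2-\langle z_U^\delta(t),e_y\rangle^2\right)d\mu_t\,dt<0\qquad\text{for all }U\in E\setminus\{0\}.
\end{equation}

2. Choose a basis $U_1,\dots,U_k$ of $E$, and define $\zeta(t):\C^k\to L^2(\R^m;\C)$ by $\zeta(t)c=\sum_jc_jz^\delta_{U_j}(t)$. Consider the real column vectors $g=(g_{U_j})_j$ and $f=\zeta(t)^*e_y$, and put $a=g+if$. For $0<\varepsilon<1$ let
\[
 Z(t)=\varepsilon e^{i\varepsilon}I+\int_{-\infty}^t\int aa^T\,d\mu_{t'}\,dt'.
\]
This is a complex symmetric $k\times k$ matrix of class $C^1$. By \eqref{eq:zprime} we have $(\zeta^*\zeta)'=\int(fg^T+gf^T)\,d\mu_t$, whence
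\begin{equation}\label{eq:imZ}
 \frac{Z-Z^*}{2i}=\varepsilon\sin\varepsilon\,I+\zeta^*\zeta>0 .
\end{equation}
All eigenvalues of $Z(t)$ thus lie in the open upper half-plane. Let $\Phi(t)$ be the sum of their arguments, taken in $(0,\pi)$. It is a continuous branch of $\arg\det Z(t)$, and so
\[
 \Phi'(t)=\im\operatorname{tr}(Z^{-1}Z')=\int\im\left(a^TZ^{-1}a\right)d\mu_t .
\]
Put $c=Z^{-1}a$. Since $a^T=a^*+2if^T$ and $a^*c=c^*Z^*c$, it follows from \eqref{eq:imZ} that
\begin{equation}\label{eq:speed}
 \im(a^Tc)\leq-\|\zeta c\|^2+2\re\langle\zeta c,e_y\rangle\leq\|e_y\|^2=b(0).
\end{equation}
Consequently $\Phi(+\infty)-\Phi(-\infty)\leq b(0)\mu(\R^d)$.

3. For large negative $t$ we have $\Phi(t)=k\varepsilon$. For large positive $t$ we have $\zeta(t)=0$, so that
\[
 Z(t)=\varepsilon e^{i\varepsilon}I+\int_\R\int(gg^T-ff^T)\,d\mu_{t'}\,dt'.
\]
The last matrix is real symmetric and independent of $\varepsilon$, and it is negative definite by \eqref{eq:smoothed}. Hence $\Phi(+\infty)\to k\pi$ as $\varepsilon\to0$. We obtain $k\pi\leq b(0)\mu(\R^d)$, and \eqref{eq:b0} completes the proof.
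\end{proof}

\section{An inequality on intervals and balls}\label{sec:ball}

Let $D\subset\R^m$ be an open ball of radius $R$. For $u\in H^1(D)$ we denote by $U$ its extension by zero, and set
\[
 S_R[u]=\int_D\left(|\nabla u|^2-u^2+(BU)^2\right)dy+\int_{\partial D}\left(2u\,BU+\frac{m-1}{2R}u^2\right)d\sigma ,
\]
where $\sigma$ is the counting measure if $m=1$.

\begin{theorem}\label{thm:ball}
For all $m\geq1$, $R>0$ and $u\in H^1(D)$ we have $S_R[u]\geq0$.
\end{theorem}

As $B$ commutes with translations, we take $D$ to be centred at the origin.

\subsection{Proof of Theorem~\ref{thm:ball} for intervals}

If $m=1$, then $b(y)=J_1(y)/(2y)$, which is integrable. Let $\tilde b(y)=\sgn(y)b(y)$. The formula $\int_0^\infty e^{-sy}J_1(y)y^{-1}dy=\sqrt{1+s^2}-s$ for $\re s>0$ shows, on letting $s\to i\xi$, that the operator $CW=W'+\tilde b*W$ has symbol $i\sgn(\xi)(\xi^2-1)_+^{1/2}$. Therefore
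\[
 \|CW\|^2=\|W'\|^2-\|W\|^2+\|BW\|^2\qquad\text{for }W\in H^1(\R).
\]
If $W$ is supported in an interval $I$, then $CW=BW$ to the right of $I$ and $CW=-BW$ to its left. The contributions from outside $I$ cancel, leaving
\[
 \int_I\left(W'^2-W^2+(BW)^2\right)dy=\int_I(W'+\tilde b*W)^2\,dy .
\]
We take $I=[-R-\delta,R+\delta]$ and let $W$ be equal to $u$ on $D$ and affine on each of the two remaining pieces of $I$. The integrals of $W'^2$ over these pieces occur on both sides and cancel. As $\delta\to0$, the functions $BW$ and $\tilde b*W$ converge uniformly to $BU$ and $\tilde b*U$, and $\tilde b*U(\pm R)=\pm BU(\pm R)$. The integrals of $2W'(\tilde b*W)$ over the two pieces thus tend to $-2u(\pm R)BU(\pm R)$. In the limit we obtain
\[
 S_R[u]=\int_{-R}^R(u'+\tilde b*U)^2\,dy\geq0 .
\]

\subsection{Balls: reduction to a boundary value problem}

From now on $m\geq2$. We equip the space $H^1$ of the unit ball $D_1$ with the equivalent Hilbert norm given by $\|u\|_*^2=\int_{D_1}|\nabla u|^2+\frac{m-1}{2}\int_{\partial D_1}u^2$. Writing $B_Ru(y)=R^m\int_{D_1}b(R(y-y'))u(y')\,dy'$, we have
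\[
 R^{2-m}S_R[u(\cdot/R)]=\|u\|_*^2+R^2\int_{D_1}\left((B_Ru)^2-u^2\right)dy+2R\int_{\partial D_1}u\,B_Ru\,d\sigma .
\]
This is the form of an operator $I+T_R$, where $T_R$ is compact and self-adjoint, depends continuously on $R$ in norm, and tends to zero as $R\to0$. The bottom of the spectrum of $I+T_R$ is thus continuous in $R$ and positive for small $R$, and it can vanish only if it is an eigenvalue. It therefore suffices to prove the following.

\begin{proposition}\label{prop:kernel}
Let $m\geq2$ and $R>0$. If $u\in H^1(D)$ is orthogonal to all of $H^1(D)$ with respect to the symmetric bilinear form associated with $S_R$, then $u=0$.
\end{proposition}

Fix such a $u$, and introduce the measure
\[
 v=(BU)\,dy|_D+u\,d\sigma|_{\partial D}.
\]
Since $b$ is even, the assumption reads
\[
 \int_D\left(\nabla u\cdot\nabla f-uf+f\,Bv\right)dy+\int_{\partial D}\left(BU+\frac{m-1}{2R}u\right)f\,d\sigma=0
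 \qquad\text{for all }f\in H^1(D).
\]
The functions $Bv$ and $BU$ are smooth, so $u\in C^\infty(\overline D)$ by elliptic regularity, and
\begin{gather}
 v-BU=0\quad\text{and}\quad(1+\Delta)U-Bv=0\qquad\text{in the open ball }D,\label{eq:interior}\\
 \partial_ru+\frac{m-1}{2R}u+BU=0\qquad\text{on }\partial D.\label{eq:boundary}
\end{gather}

As $B$ is a radial multiplier, the expansion in an orthonormal basis of real spherical harmonics is orthogonal for $S_R$. We may thus assume that, in polar coordinates,
\[
 u=r^{-(m-1)/2}u_0(r)Y(\theta),\qquad BU=r^{-(m-1)/2}v_0(r)Y(\theta),
\]
where $Y$ is a real homogeneous harmonic polynomial of some degree $\ell\geq0$. Then \eqref{eq:boundary} becomes
\begin{equation}\label{eq:radialbc}
 u_0'(R)+v_0(R)=0 .
\end{equation}
Put $\nu=\ell+m/2-1$, so that $2\nu$ is a nonnegative integer, and let $j(x)=\sqrt x\,J_\nu(x)$. By the Bochner--Hecke formula~\cite[Chapter~IV, Theorem~3.10]{stwe},
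\[
 \hat U(\xi)=c\,Y(\xi)h(|\xi|^2),\qquad\hat v(\xi)=c\,Y(\xi)w(|\xi|^2),\qquad c=(2\pi)^{m/2}(-i)^\ell,
\]
where
\begin{equation}\label{eq:hw}
\begin{aligned}
 \rho^{\nu+1/2}h(\rho^2)&=\int_0^Ru_0(r)j(\rho r)\,dr,\\
 \rho^{\nu+1/2}w(\rho^2)&=\int_0^Rv_0(r)j(\rho r)\,dr+u_0(R)j(\rho R).
\end{aligned}
\end{equation}
The functions $h$ and $w$ are entire and real on the real axis. Since $|z^{-\nu}J_\nu(z)|\leq Ce^{|\im z|}$, they satisfy $|h(\rho^2)|+|w(\rho^2)|\leq Ce^{R|\im\rho|}$ for $\rho\in\C$.

\subsection{Transfer to an interval}

We combine $h$ and $w$ into the single entire function
\[
 \chi(\kappa)=w(1-\kappa^2)-\kappa\,h(1-\kappa^2).
\]
By \eqref{eq:roots}, $|\chi(\kappa)|\leq C(1+|\kappa|)e^{R|\re\kappa|}$. Hence there is a real distribution $\phi_0$ on $\R$, supported in $[-R,R]$, such that $\chi(\kappa)=\langle\phi_0,e^{-\kappa x}\rangle$. We put $\phi=e^{-x}\phi_0$, so that
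\[
 \hat\phi_0(\eta)=\chi(i\eta),\qquad\hat\phi(\eta)=\chi(1+i\eta).
\]
Let $M_\nu$ be the Fourier multiplier on $\R$ with symbol
\begin{equation}\label{eq:symbol}
 m_\nu(\eta)=\sgn(\eta)\,(1+i\eta)(2+i\eta)^\nu(-i\eta)^\nu .
\end{equation}
The next two lemmas translate \eqref{eq:interior} and \eqref{eq:radialbc}, respectively, into properties of $\phi$.

\begin{lemma}\label{lem:equation}
We have $M_\nu\phi=0$ on $(-R,R)$.
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty(-R,R)$ be real, and write
\[
 \Theta(\kappa)=\int\vartheta(x)e^{\kappa x}\,dx=p(1-\kappa^2)-\kappa\,q(1-\kappa^2),
\]
where $p$ and $q$ are entire and real on the real axis. The functions $Y(\xi)p(\xi\cdot\xi)$ and $Y(\xi)q(\xi\cdot\xi)$ decay rapidly on $\R^m$. By \eqref{eq:roots}, they are bounded on $\C^m$ by $C(1+|\xi|)^\ell e^{R'|\im\xi|}$ for some $R'<R$. They are therefore Fourier transforms of functions in $C_c^\infty(D)$, against which we test the two equations in \eqref{eq:interior}. With $\tau=|\xi|^2$, Parseval's identity gives
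\[
 \int_0^\infty\left(w-(1-\tau)_+^{1/2}h\right)p\,\tau^\nu d\tau=0,\qquad
 \int_0^\infty\left((1-\tau)h-(1-\tau)_+^{1/2}w\right)q\,\tau^\nu d\tau=0 .
\]
Put $\kappa=\sqrt{1-\tau}$ for $\tau\leq1$ and $\kappa=i\sqrt{\tau-1}$ for $\tau\geq1$. The sum of the two integrands is then the real part of $(w-\kappa h)(p-\kappa q)\tau^\nu$. Hence
\[
 \re\int_\Gamma\chi(\kappa)\Theta(\kappa)\,\kappa\,(1-\kappa)^\nu(1+\kappa)^\nu\,d\kappa=0,
\]
where $\Gamma$ runs from $1$ to $0$ and then up the imaginary axis.

The integrand is holomorphic in the strip $0<\re\kappa<1$, continuous on its closure, and decays rapidly there as $\im\kappa\to\infty$. We may thus replace $\Gamma$ by the half-line $\kappa=1+i\eta$, $\eta\geq0$. The values of the integrand at $1\pm i\eta$ are complex conjugates, so that
\[
 \int_\R m_\nu(\eta)\,\hat\phi(\eta)\,\Theta(1+i\eta)\,d\eta=0 .
\]
This says that $\langle M_\nu\phi,e^x\vartheta\rangle=0$, and $\vartheta$ was arbitrary.
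\end{proof}

\begin{lemma}\label{lem:regularity}
We have $\phi\in H^{\nu-1/2}(\R)$ and $\phi\in H^{\nu+3/2}_{\rm loc}((-\infty,R))$.
\end{lemma}

\begin{proof}
It suffices to prove this for $\phi_0$. The function $r^{-(m-1)/2}j(\rho r)Y(\theta)$ is a smooth solution of $-\Delta f=\rho^2f$ in $\R^m$. Moreover, $j$ is bounded on $(0,\infty)$ and $j'$ is bounded at infinity. Applying Green's formula in $D$ twice to each of $u$ and $BU$, we find that, as $\rho\to+\infty$,
\begin{align*}
 \int_0^Ru_0(r)j(\rho r)\,dr&=-\frac{u_0(R)j'(\rho R)}{\rho}+\frac{u_0'(R)j(\rho R)}{\rho^2}+\bo(\rho^{-3}),\\
 \int_0^Rv_0(r)j(\rho r)\,dr&=-\frac{v_0(R)j'(\rho R)}{\rho}+\bo(\rho^{-2}).
\end{align*}
Let $\eta>0$ and $\rho=\sqrt{1+\eta^2}$, so that $\eta/\rho=1+\bo(\rho^{-2})$. By \eqref{eq:hw} and \eqref{eq:radialbc}, the leading terms of $\chi(i\eta)=w(\rho^2)-i\eta h(\rho^2)$ factorise:
\[
 \rho^{\nu+1/2}\chi(i\eta)=\left(u_0(R)-\frac{iu_0'(R)}{\rho}\right)\bigl(j(\rho R)+ij'(\rho R)\bigr)+\bo(\rho^{-2}).
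\]
Hankel's asymptotic expansion of $J_\nu$ gives
\[
 j(x)+ij'(x)=\sqrt{2/\pi}\,e^{-i(x-\nu\pi/2-\pi/4)}\left(1-i\,\frac{4\nu^2-1}{8x}\right)+\bo(x^{-2}).
\]
Since $\rho=\eta+1/(2\eta)+\bo(\eta^{-3})$, there are constants $c_0$ and $c_1$ such that
\[
 \hat\phi_0(\eta)=e^{-iR\eta}\left(c_0\eta^{-\nu-1/2}+c_1\eta^{-\nu-3/2}\right)+\bo(\eta^{-\nu-5/2})\qquad\text{as }\eta\to+\infty .
\]
As $\hat\phi_0(-\eta)=\overline{\hat\phi_0(\eta)}$, an expansion of the same form in powers of $|\eta|$ holds as $\eta\to-\infty$. In particular $\phi_0\in H^{\nu-1/2}(\R)$. The explicit terms, cut off smoothly near $\eta=0$, form the Fourier transform of a distribution which is smooth away from $x=R$. The remainder is the Fourier transform of an element of $H^{\nu+3/2}(\R)$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:ball}}

By Lemmas~\ref{lem:equation} and~\ref{lem:regularity}, the translate $\phi(\cdot-R)$ satisfies the assumptions of Proposition~\ref{prop:unique} in the Appendix with $a=2R$. Hence $\phi=0$, and so $\chi=0$. The odd part of $\chi$ then gives $h=0$, that is, $u=0$. This proves Proposition~\ref{prop:kernel}, and with it Theorem~\ref{thm:ball}. \qed

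\section{Domains with round sections: Proof of Theorems~\ref{thm:dirichlet} and~\ref{thm:robin}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
By scaling, it suffices to show that $\gamma_k(\Omega)<1$ implies $k\leq(2\pi)^{-d}\omega_d|\Omega|$. Let $E\subset C_c^\infty(\Omega)$ be a $k$-dimensional space whose nonzero elements satisfy $\int|\nabla u|^2<\int u^2$. Applying Theorem~\ref{thm:ball} on each nonempty section and integrating in $t$, we obtain
\[
 \int_\Omega(\partial_tu)^2\,dx<\int_\Omega\left(u^2-|\nabla_yu|^2\right)dx\leq\int_\Omega(Bu)^2\,dx
 \qquad\text{for }u\in E\setminus\{0\}.
\]
The claim now follows from Proposition~\ref{prop:phase}, with $\mu=\mu_0$ equal to Lebesgue measure on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robin}]
Put $\beta=\alpha-\frac{d-2}{2}K$, so that $0<\beta\leq\alpha$ almost everywhere. We may assume that $V_\alpha(\Omega)<\infty$. By scaling, it suffices to show that $\lambda_k(\Omega,\alpha)<1$ implies $k\leq(2\pi)^{-d}\omega_dV_\alpha(\Omega)$.

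1. Define
\[
 \mu=dx|_\Omega+\beta^{-1}d\sigma|_{\partial\Omega},\qquad
 \mu_0=dx|_\Omega+\beta^{-1}d\sigma|_{\partial\Omega\cap\{n_y\neq0\}},
\]
so that $\mu(\R^d)=V_\alpha(\Omega)$. The tangential gradient of $t$ on $\partial\Omega$ has length $|n_y|$. The coarea formula therefore gives, for Borel functions $F\geq0$,
\begin{equation}\label{eq:coarea}
 \int_{\partial\Omega}F|n_y|\,d\sigma=\int_\R\int_{(\partial\Omega)_t}F\,d\mathcal H^{d-2}\,dt\geq\int_\R\int_{\partial(\Omega_t)}F\,d\mathcal H^{d-2}\,dt .
\end{equation}
The equality shows that the projection of $\mu_0$ onto the $t$-axis is absolutely continuous.

2. Let $u\in C^\infty(\overline\Omega)$, and let $U$ be equal to $u$ in $\Omega$ and to zero elsewhere. By the divergence theorem $\partial_tU=g_U\mu$, where $g_U=\partial_tu$ in $\Omega$ and $g_U=-\beta n_tu$ on $\partial\Omega$. Thus
\begin{equation}\label{eq:kinetic}
 \int g_U^2\,d\mu=\int_\Omega(\partial_tu)^2\,dx+\int_{\partial\Omega}\beta n_t^2u^2\,d\sigma .
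\end{equation}
On the other hand, Theorem~\ref{thm:ball} applied on each section, together with \eqref{eq:coarea}, yields
\[
 \int_\Omega u^2\,dx\leq\int_\Omega\left(|\nabla_yu|^2+(BU)^2\right)dx+\int_{\partial\Omega}\left(2|n_y||u\,BU|+\frac{d-2}{2}Ku^2\right)d\sigma .
\]
Where $n_y\neq0$ we use $2|n_y||u\,BU|\leq\beta|n_y|^2u^2+\beta^{-1}(BU)^2$. Adding \eqref{eq:kinetic} and recalling that $n_t^2+|n_y|^2=1$, we arrive at
\[
 \int g_U^2\,d\mu-\int(BU)^2\,d\mu_0\leq\int_\Omega\left(|\nabla u|^2-u^2\right)dx+\alpha\int_{\partial\Omega}u^2\,d\sigma .
\]
By \eqref{eq:negative}, the right-hand side is negative definite on a space of dimension $k$. Proposition~\ref{prop:phase} completes the proof.
\end{proof}

\appendix

\section{A convolution equation on an interval}

Here we prove the uniqueness statement used in Section~\ref{sec:ball}. We first reduce the equation to a finite-dimensional problem, and then count zeros by Descartes' rule of signs for power series~\cite[Part~Five, Chapter~1]{posz}. This rule states that a nonzero real entire function has no more positive zeros, counted with multiplicity, than its sequence of Taylor coefficients has changes of sign. We need the following immediate consequence.

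\begin{lemma}\label{lem:descartes}
Let $c_n>0$ for $n\geq0$, and let $Q$ be a real polynomial of degree at most $N$. If $\sum_{n\geq0}c_nQ(n)x^n$ is entire and has more than $N$ positive zeros, counted with multiplicity, then it vanishes identically.
\end{lemma}

\begin{proposition}\label{prop:unique}
Let $2\nu$ be a nonnegative integer, let $a>0$, and let $M_\nu$ be the multiplier with symbol \eqref{eq:symbol}. Let $\phi$ be a real distribution supported in $[0,a]$ which belongs to $H^{\nu-1/2}(\R)$ and to $H^{\nu+3/2}_{\rm loc}((-\infty,a))$. If $M_\nu\phi=0$ on $(0,a)$, then $\phi=0$.
\end{proposition}

We write $\partial=d/dx$ and distinguish two cases, which correspond to odd and even $d$, respectively.

\subsection{Integer values of $\nu$}

Put $\psi=(\partial+1)(\partial+2)^\nu\phi$. This is a real distribution supported in $[0,a]$. It belongs to $H^{-3/2}(\R)$, and near $0$ it belongs to $H^{1/2}\subset L^4$. Up to a nonzero constant, $M_\nu\phi$ is the $\nu^{\rm th}$ derivative of the Hilbert transform of $\psi$. Hence the function
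\[
 \Psi(z)=\left\langle\psi,\frac1{z-x}\right\rangle,\qquad z\in\C\setminus[0,a],
\]
satisfies $\Psi(x+i0)+\Psi(x-i0)=2p(x)$ on $(0,a)$ in the sense of distributions, where $p$ is a real polynomial of degree less than $\nu$. If $\nu=0$, this means that $p=0$.

1. We solve this jump problem by the classical method for the finite Hilbert transform. The function $r(z)=z^{-1}(1-a/z)^{-3/2}$ is holomorphic and has no zeros in $\C\setminus[0,a]$, and its boundary values on the two sides of $(0,a)$ are opposite. Therefore
\[
 P=(\Psi-p)/r
\]
has equal distributional boundary values on the two sides, and extends holomorphically to $\C\setminus\{0,a\}$; see~\cite[Section~3.1]{horm}. Near $0$ and $a$ it is bounded by a power of $1/|\im z|$. By the sub-mean value property of $\log|P|$, it is then bounded by a negative power of the distance to these points, which are thus at worst poles.

For small $s>0$ we have
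\[
 |\Psi(a+is)|\leq\|\psi\|_{H^{-3/2}}\left\|(a+is-\cdot)^{-1}\right\|_{H^{3/2}}\leq Cs^{-2},
 \qquad|\Psi(is)|\leq Cs^{-1/4},
\]
the second bound following from H\"older's inequality near $0$. Since $|r(a+is)|$ and $|r(is)|$ are comparable to $s^{-3/2}$ and $s^{1/2}$, we get $P(a+is)=\bo(s^{-1/2})$ and $P(is)=\bo(s^{-3/4})$. So $P$ has no poles. As $P(z)=\bo(|z|^\nu)$ at infinity, it is a polynomial $\sum_{j=0}^\nu P_jz^j$, and its coefficients are real.

2. Comparing the coefficients of $z^{-n-1}$ in $\Psi=p+Pr$ at infinity gives
\[
 \langle\psi,x^n\rangle=\sum_{j=0}^\nu P_j\,a^{n+j}\frac{\Gamma(n+j+3/2)}{\Gamma(3/2)\,(n+j)!}=\frac{a^n\,\Gamma(n+3/2)}{(n+\nu)!}\,Q(n),\qquad n\geq0,
\]
where $Q$ is a real polynomial of degree at most $\nu$. Consequently
\[
 \sum_{n\geq0}\frac{a^n\,\Gamma(n+3/2)}{n!\,(n+\nu)!}\,Q(n)\,s^n=\langle\psi,e^{sx}\rangle=(1-s)(2-s)^\nu\langle\phi,e^{sx}\rangle .
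\]
The right-hand side has at least $\nu+1$ positive zeros. By Lemma~\ref{lem:descartes} it vanishes identically, and so $\phi=0$. \qed

\subsection{Half-integer values of $\nu$}

Let $\nu=l+1/2$ with $l\geq0$ an integer. Since $i\sgn(\eta)(-i\eta)^{1/2}=(i\eta)^{1/2}$, the symbol $m_\nu(\eta)$ is a nonzero constant multiple of $T(i\eta)$, where
\[
 T(s)=(s+1)\,s^\nu(s+2)^\nu .
\]
This function is holomorphic in the right half-plane, and continuous and polynomially bounded on its closure. Thus $\psi=T(\partial)\phi$ is a real tempered distribution supported in $[0,\infty)$, whose Laplace transform is that of $\phi$ multiplied by $T$.

1. As $\psi$ vanishes on $(0,a)$, it coincides on $(-\infty,a)$ with $q(\partial)\delta_0$ for some real polynomial $q$. Convolving with the inverse Laplace transform of $1/T$, which is supported in $[0,\infty)$, we see that $\phi$ coincides on $(-\infty,a)$ with the inverse Laplace transform of
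\[
 \frac{q(s)}{T(s)}=q(s)\,s^{-2l-2}(1+1/s)^{-1}(1+2/s)^{-\nu}.
\]
This is a Laurent series converging for $|s|>2$, and it may be inverted term by term. Since $\phi$ belongs to $H^{l+2}$ near $0$, the leading power of $s$ is at most $-l-3$. Hence $\deg q\leq l-1$, and the inverse transform is given for $x>0$ by a real entire function $F$ with $F(0)=0$. As $\phi\in H^l(\R)$ is supported in $[0,a]$, it equals $F$ on $(0,a)$ and zero elsewhere, and $F$ has a zero of order at least $l$ at $a$. If $l=0$, then $q=0$ and so $\phi=0$.

2. Suppose now that $l\geq1$, and let $G=e^x(e^xF)'$. This function has a zero of order at least $l-1$ at $a$ and, by Rolle's theorem, a further zero in $(0,a)$. We write
\[
 q(s-2)=\sum_{j=0}^{l-1}q_j\,s^j(s-2)^{l-1-j}
\]
with real coefficients $q_j$. The Laplace transform of $G$ is then
\[
 \frac{q(s-2)}{s^\nu(s-2)^\nu}=s^{-l-2}\sum_{j=0}^{l-1}q_j\,(1-2/s)^{-j-3/2}.
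\]
Expanding the binomials and inverting, we find
\[
 G(x)=x^{l+1}\sum_{n\geq0}\frac{2^n\,\Gamma(n+3/2)}{n!\,(n+l+1)!}\,Q(n)\,x^n,
\]
where $Q$ is a real polynomial of degree at most $l-1$. Since $G$ has at least $l$ positive zeros, Lemma~\ref{lem:descartes} gives $G=0$. Together with $F(0)=0$ this implies $F=0$, and hence $\phi=0$. \qed

\end{document}
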